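# THE BURTON–CABRERA–FRANK EQUATIONS FOR CURVED STEPS AS THE LIMIT OF AN ATOMISTIC LATTICE MODEL

Claude

*Autonomous unpublished manuscript*

We consider a lattice model of a stepped crystal surface in 2+1 dimensions. Adatoms at a fixed positive coverage hop with exclusion, are deposited and desorbed, and attach to and detach from the kinks of a periodic train of steps. We prove that, as the lattice spacing tends to zero, the steps and the adatom density converge in probability to the unique solution of a quasistatic Burton–Cabrera–Frank free boundary problem, with Ehrlich–Schwoebel asymmetry, step permeability and an anisotropic Gibbs–Thomson term. The initial steps need only be Lipschitz. Convergence holds until two steps touch, and for all time if there is one step per period. The limiting boundary conditions contain corrections proportional to the coverage, of the form predicted by continuum thermodynamics.

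## 1. Introduction: Step flow on crystal surfaces.

A crystal cut at a small angle to a lattice plane exposes flat *terraces* separated by *steps* one atom high. Atoms arriving from the vapor wander over the terraces as *adatoms* until they evaporate or are captured at a *kink* of a step. The crystal grows by the resulting advance of the steps.

Burton, Cabrera and Frank [3] described this mechanism in 1951 by a free boundary problem, now known as the BCF model. The adatom density solves a diffusion equation on each terrace, and each step moves according to the flux that it receives. In the modern form of the model this flux is proportional to the excess of the density over a curvature-dependent equilibrium value. The constant of proportionality differs on the two sides of the step, because of the Ehrlich–Schwoebel barrier [17], and this asymmetry can make straight steps meander [2].

These equations were postulated, and deriving them from the motion of individual atoms has remained a problem. Patrone and Margetis [15], Patrone, Einstein and Margetis [14] and Lu, Liu and Margetis [13] gave formal derivations for dilute adatoms on a one-dimensional surface. There a step is a point, with neither kinks nor curvature. Corrections due to correlations between adatoms were studied in the same setting by Schneider and Margetis [16]. For two-dimensional surfaces there are mean-field kinetic models [4] and boundary conditions supported by simulation [19]. The authors of [14] remark that, to their knowledge, no derivation of a fully two-dimensional BCF theory had been achieved.

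In this paper we give such a derivation, with proof. As far as we know it is the first in which the steps are curved and the number of adatoms is macroscopic. The line tension and the dependence of the kinetic coefficients on orientation are not inserted into the model, but arise from the statistics of the kinks.

(The closest rigorous results that we know treat the two halves of the problem separately. Stefan problems without surface tension have been derived from lattice gases, for example by Chayes and Swindle [6]. Motion by curvature has been derived for interfaces that do not exchange mass with a diffusing field; see Spohn [18] and Lacoin, Simenhaus and Toninelli [12]. Our steps, if placed in a prescribed external field, would be weakly asymmetric exclusion processes as in [11].)

The derivation also decides, for this model, what the boundary conditions should be. Cermelli and Jabbour [5] argued on thermodynamic grounds that the usual conditions omit a term involving the jump of the adatom density across the step. Guin et al. [8] argued that this term, and the advection of adatoms by the moving step, matter for stability even in slow growth. Both terms appear in our limit.

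We use the entropy method of Guo, Papanicolaou and Varadhan [9], in the Feynman–Kac form of [11]. The main difficulty is that a step is driven by density variations of order $1/N$, read at single sites along a rough moving boundary, where the noise is of order one. Section 3 develops the estimates that deal with this, and Section 4 contains the convergence proof.

## 2. The two models.

2.1. *Steps and terraces.* Fix an integer $n\ge1$, a rational $\ell>0$, and parameters
$$\rho\in(0,1),\qquad \lambda>0,\qquad F\in\mathbb R,\qquad k_+>0,\qquad k_-,k_0\ge0 .$$
They represent the equilibrium coverage, the desorption rate, the excess deposition flux, the attachment rates on the two sides of a step, and the permeability. We write
$$\chi=\rho(1-\rho),\qquad k=k_++k_-,\qquad m(p)=\tfrac12(1-p^2),$$
and $\mathbb T=\mathbb R/\mathbb Z$, $\mathbb D=\mathbb T\times(\mathbb R/\ell\mathbb Z)$. The inner product of $L^2(\mathbb D)$ is $(\cdot,\cdot)$.

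A *train* is a sequence $h=(h_i)_{i\in\mathbb Z}$ of 1-Lipschitz functions on $\mathbb T$ such that $h_{i+n}=h_i+\ell$ and
$$\operatorname{gap}(h):=\min_{i,x}\,(h_{i+1}(x)-h_i(x))>0 .$$
The $i$th terrace is $\Omega_i=\{h_i(x)<y<h_{i+1}(x)\}$, and the crystal has height $-i$ there. Sums over $i$ run over one period.

Let $u$ be a function on $\mathbb D$ that is in $H^1$ on each terrace. Its traces on step $i$ from $\Omega_i$ (in front) and from $\Omega_{i-1}$ (behind) are written $u_i^+$ and $u_i^-$. They are functions of $x$, and we put $[u]_i=u_i^+-u_i^-$.

2.2. *The continuum equations.* The unknowns are a train $h(t)$ and the rescaled excess adatom density $u(t)$. The attachment currents are
$$j_i^\pm=k_\pm\Big(\partial_x^2h_i+m(\partial_xh_i)\,\big(u_i^\pm-\rho[u]_i\big)\Big).\tag{2.1}$$
With $\partial_\perp=\partial_y-(\partial_xh_i)\partial_x$ on step $i$, the equations are
$$\partial_th_i=j_i^++j_i^-,\tag{2.2}$$
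$$-\Delta u+\lambda u=F\ \text{ in }\Omega_i,\qquad \pm\big((\partial_\perp u)_i^\pm+\rho\,\partial_th_i\big)=j_i^\pm\pm k_0[u]_i .\tag{2.3}$$

DEFINITION 2.1. A pair $(h,u)$ *solves* (BCF) *on* $[0,T]$ *with initial train* $h^0$ if the following hold.

- (Regularity) Each $h(t)$ is a train, $h_i\in H^1(0,T;L^2(\mathbb T))\cap L^2(0,T;H^2(\mathbb T))$, and $\int_0^T\sum_i\|u(t)\|^2_{H^1(\Omega_i(t))}\,dt<\infty$.
- (Steps) Equation (2.2) holds almost everywhere, and $h(0)=h^0$.
- (Terraces) For almost every $t$, and every $\phi$ on $\mathbb D$ that is in $H^1$ on each terrace,
$$\sum_i\int_{\Omega_i}\big(\nabla u\cdot\nabla\phi+(\lambda u-F)\phi\big)+\sum_i\int_{\mathbb T}\Big(k_0[u]_i[\phi]_i+\sum_\pm j_i^\pm\big(\phi_i^\pm-\rho[\phi]_i\big)\Big)dx=0 .\tag{2.4}$$

Given (2.2), equation (2.4) is the weak form of (2.3).

REMARK. Where $|\partial_xh_i|<1$ we can write
$$j_i^\pm=k_\pm\, m(\partial_xh_i)\,(u_i^\pm-\rho[u]_i-\kappa_i),\qquad \kappa_i=-2\,\partial_x\big(\Sigma'(\partial_xh_i)\big),$$
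where $\Sigma(p)=\frac{1+p}2\log\frac{1+p}2+\frac{1-p}2\log\frac{1-p}2$ is the free energy of a lattice path of slope $p$. Thus $\kappa_i$ is the Gibbs–Thomson term, and $m$ is the density of kinks. Deleting the terms that contain $\rho$ gives the usual quasistatic BCF system.

2.3. *The lattice dynamics.* Let $N$ be a large even integer such that $\ell N$ is also an even integer. The *sites* are the points $(x,y)\in\mathbb Z_N\times\mathbb Z$ with $x+y$ odd, and neighbors differ by $(\pm1,\pm1)$. This is the square lattice turned through $45^\circ$. Let $\Lambda$ be the set of sites modulo $(0,\ell N)$. An adatom configuration is an element $\eta\in\{0,1\}^\Lambda$, and $\nu$ is the Bernoulli($\rho$) product measure.

A *lattice step* is a function $\mathbb Z_N\to\mathbb Z$ with increments $\pm1$ whose value at $x$ has the parity of $x$. A *lattice train* is a sequence $Y=(Y_i)$ of lattice steps with $Y_{i+n}=Y_i+\ell N$ and $Y_{i+1}>Y_i$. The terrace $\mathcal T_i$ consists of the sites with $Y_i(x)<y<Y_{i+1}(x)$. An edge is *internal* if its ends lie in the same terrace, and *cut* otherwise.

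Step $i$ has a *valley* or a *peak* at $x$ if $Y_i$ has a local minimum or maximum there. In both cases the *kink site* is
$$z_x=\big(x,\tfrac12(Y_i(x-1)+Y_i(x+1))\big).$$
To *raise* a valley or *lower* a peak is to change $Y_i(x)$ by $+2$ or $-2$. This transfers $z_x$ from one terrace to the other. Put
$$u_z=\frac N\chi(\eta(z)-\rho),\qquad \mathsf o(z)=\frac{\eta(z)}\rho=1+\frac{(1-\rho)u_z}N,\qquad \mathsf v(z)=\frac{1-\eta(z)}{1-\rho}=1-\frac{\rho u_z}N .\tag{2.5}$$

DEFINITION 2.2. The *$N$th lattice model* is the Markov chain $(Y(t),\eta(t))$ with the following moves. All moves are performed periodically in $y$, and those that would make two steps meet are suppressed.

- (Hopping) The values of $\eta$ at the ends of an edge are exchanged at rate $N^3/(2\chi)$ if the edge is internal, and at rate $k_0N^2/(2\chi)$ if it is cut.
- (Vapor) A site $z$ is filled at rate $(\lambda N+F)\mathsf v(z)$ and emptied at rate $\lambda N\mathsf o(z)$.
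- (Attachment from the front) At rate $k_+N^2\mathsf o(z_x)$ a valley is raised and $z_x$ is emptied. At rate $k_+N^2\mathsf v(z_x)$ a peak is lowered and $z_x$ is filled.
- (Attachment from behind) Let $z'=z_x+(\varsigma,-1)$, for each $\varsigma=\pm1$. At rate $\frac12k_-N^2\mathsf v(z_x)\mathsf o(z')$ a valley is raised and $z'$ is emptied. At rate $\frac12k_-N^2\mathsf v(z_x)\mathsf v(z')$ a peak is lowered and $z'$ is filled.

In the third move an adatom sitting in a kink binds to the crystal. In the fourth an adatom on the upper terrace drops into an empty kink. Only the vapor moves change the number of atoms. When $F=0$ every move is reversible for the product of counting measure on trains with $\nu$.

2.4. *The main theorem.* Let $h_i^N(t,\cdot)$ be the linear interpolation of $x/N\mapsto Y_i(t,x)/N$. To a site $z$ attach the cell $\{w:|w-z/N|_1<1/N\}$, of area $2/N^2$. Let $u^N(t)$ be the function on $\mathbb D$ equal to $u_z$ on this cell. Up to a null set, the cells of $\mathcal T_i$ tile the $i$th terrace of $h^N$.

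THEOREM 2.3. *Let $h^0$ be any train.*

(a) *There are $T^*\in(0,\infty]$ and a pair $(h,u)$ which, for each $T<T^*$, is the unique solution of* (BCF) *on $[0,T]$ with initial train $h^0$. If $T^*<\infty$, then $\inf_{t<T^*}\operatorname{gap}(h(t))=0$. In particular $T^*=\infty$ when $n=1$.*

(b) *Suppose that $Y(0)$ is deterministic, that $h^N(0)\to h^0$ uniformly, and that the law of $\eta(0)$ has relative entropy $O(N)$ with respect to $\nu$. Then, for every $T<T^*$ and every continuous $\psi$ on $[0,T]\times\mathbb D$,*
$$\sup_{t\le T}\max_i\|h_i^N(t)-h_i(t)\|_\infty\to0,\qquad \int_0^T(u^N(t),\psi(t))\,dt\to\int_0^T(u(t),\psi(t))\,dt$$
*in probability as $N\to\infty$.*

Initial conditions as in (b) exist for every $h^0$. Take $\eta(0)$ with law $\nu$, and let $Y_i(0,x)$ be the largest integer with the parity of $x$ that does not exceed $Nh_i^0(x/N)$.

2.5. *The three time scales.* Hopping is $N$ times faster than attachment and $N^2$ times faster than desorption. Under this scaling both the attachment length and the diffusion length are comparable with the terrace width, so all the BCF mechanisms survive in the limit. Adatoms cross a terrace in time $1/N$, which is why (2.3) is elliptic. At a fixed time, $u^N$ carries thermal white noise of order one, which is why the theorem integrates $u^N$ over time.

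## 3. Preliminary results.

Constants $C$ may depend on the parameters, on $T$, on the entropy bound and on the number $R$ fixed in Section 3.2. They never depend on $N$, and $N$ is always taken sufficiently large.

3.1. *Uniqueness for the continuum equations.*

PROPOSITION 3.1. *Two solutions of* (BCF) *on $[0,T]$ with the same initial train coincide. If a solution has gap at least $\gamma$ on $[0,T]$, then $\max_{1\le i\le n}\|h_i(t)\|_\infty\le C_\gamma(1+T)$ for $t\le T$, where $C_\gamma$ depends only on $\gamma$, $h^0$ and the parameters.*

PROOF. Let $w_i=h_{i+1}-h_i\in[\gamma,\ell]$ and $U_i(x,s)=u(x,h_i(x)+sw_i(x))$. Then $U$ lies in $\mathcal V=H^1(\mathbb T\times(0,1))^n$. For $\Phi\in\mathcal V$ put
$$\Theta_i\Phi=\sum_\pm k_\pm(\Phi_i^\pm-\rho[\Phi]_i),$$
where $\Phi_i^+=\Phi_i(\cdot,0)$ and $\Phi_i^-=\Phi_{i-1}(\cdot,1)$. The map $\Theta_i$ is bounded from $\mathcal V$ to $H^{1/2}(\mathbb T)$. The equations become
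$$\partial_th_i-k\,\partial_x^2h_i=m(\partial_xh_i)\,\Theta_iU,\qquad B_h(U,\Phi)=\sum_i\Big(F\iint w_i\Phi_i-\int\partial_x^2h_i\;\Theta_i\Phi\Big).\tag{3.1}$$
Here, with $D_i=\partial_x-w_i^{-1}((1-s)\partial_xh_i+s\,\partial_xh_{i+1})\partial_s$,
$$\begin{aligned}B_h(U,\Phi)={}&\sum_i\iint\big(D_iU_i\,D_i\Phi_i+w_i^{-2}\partial_sU_i\,\partial_s\Phi_i+\lambda U_i\Phi_i\big)w_i\\&+\sum_i\int\Big(k_0[U]_i[\Phi]_i+m(\partial_xh_i)\sum_\pm k_\pm(U_i^\pm-\rho[U]_i)(\Phi_i^\pm-\rho[\Phi]_i)\Big).\end{aligned}$$
Since the slopes are at most 1, $m\ge0$ and $\lambda>0$, this form is bounded and coercive on $\mathcal V$, with constants depending only on $\gamma$ and the parameters. Its coefficients are Lipschitz functions of the widths and slopes.

Take $\Phi=U$ and use $\|\partial_x^2h\|_{H^{-1/2}}\le C\|\partial_xh\|_{L^2}^{1/2}\|\partial_x^2h\|_{L^2}^{1/2}$. This gives
$$\|U\|_{\mathcal V}\le C\big(1+\|\partial_x^2h\|_{L^2}^{1/2}\big).\tag{3.2}$$
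Multiplying the first equation of (3.1) by $-\partial_x^2h_i$ and using (3.2), we get $\int_0^T\|\partial_x^2h\|_{L^2}^2\le C_\gamma(1+T)$. The same bound follows for $\partial_th$. As the steps are 1-Lipschitz, this proves the second assertion.

Now let $(\tilde h,\tilde U)$ be another solution, let $\gamma$ bound both gaps from below, and put $d=h-\tilde h$. Subtracting the two elliptic equations gives
$$\|U-\tilde U\|_{\mathcal V}\le C\|d\|_{H^{3/2}}+C(1+\|\tilde U\|_{\mathcal V})\|d\|_{W^{1,\infty}} .$$
Both norms of $d$ on the right are at most $C\|d\|_{H^1}^{1/2}\|d\|_{H^2}^{1/2}$. Hence
$$\|\partial_td-k\,\partial_x^2d\|_{L^2}\le C(1+\|\tilde U\|_{\mathcal V})\,\|d\|_{H^1}^{1/2}\|d\|_{H^2}^{1/2}.$$
Pairing with $d-\partial_x^2d$ and using Young's inequality, we obtain
$$\frac d{dt}\|d\|_{H^1}^2\le C(1+\|\tilde U\|_{\mathcal V}^4)\,\|d\|_{H^1}^2 .$$
By (3.2), $\|\tilde U\|_{\mathcal V}^4$ is integrable in time. Gronwall's lemma gives $d=0$, and then $U=\tilde U$. $\square$

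3.2. *An exponential estimate.* Fix $T>0$ and $R\ge1$. Let $\mathcal K$ be the set of trains satisfying
$$\operatorname{gap}(h)\ge1/R,\qquad \|h_i\|_\infty\le R\quad(1\le i\le n).\tag{3.3}$$
It is compact in the uniform norm. We assume that $h^0$ satisfies (3.3) strictly, and that the initial conditions are as in Theorem 2.3(b).

Let $\mathcal Y$ be the set of lattice trains with $h^N\in\mathcal K$, and let $\mathcal X=\mathcal Y\times\{0,1\}^\Lambda$. Let $\tau_N$ be the minimum of $T$ and the exit time from $\mathcal X$.

Let $\pi$ be $|\mathcal Y|^{-1}$ times the product of $\nu$ with counting measure on *all* $n$-tuples of lattice steps, ordered or not. Its restriction to $\mathcal X$ is a probability measure. Since $|\mathcal Y|\le e^{CN}$, the initial law has relative entropy at most $CN$ with respect to it.

Throughout this section $\varphi$ is a real function that vanishes off $\mathcal X$ and has $\|\varphi\|=1$, where $\|\cdot\|$ is the norm of $L^2(\pi)$. We write $\mathsf E_\varphi V=\int V\varphi^2\,d\pi$, and $\nabla_\sigma\varphi=\varphi\circ\sigma-\varphi$ for a map $\sigma$. We use the following differences.

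- $\nabla_e$ exchanges $\eta$ across the edge $e$, if $Y\in\mathcal Y$ and $e$ is internal.
- $\nabla_z$ changes $\eta(z)$ to $1-\eta(z)$.
- $\nabla^+_{i,x}$ raises a valley of $Y_i$ at $x$ and empties its kink site, if that site is occupied.
- $\nabla_{i,x}$ raises a valley or lowers a peak of $Y_i$ at $x$, leaving $\eta$ unchanged.

Each map is the identity where its conditions fail. Set
$$\mathcal E=\mathcal E(\varphi)=N^2\sum_e\|\nabla_e\varphi\|^2+\sum_z\|\nabla_z\varphi\|^2+N\sum_{i,x}\|\nabla_{i,x}^+\varphi\|^2 .$$

The generator is $L=L_0+FL_1$, where $L_0$ is reversible and $L_1=\sum_z\mathsf v(z)\nabla_z$. No move into or out of $\mathcal X$ is suppressed, so $\langle\varphi,L_0\varphi\rangle_\pi\le-cN\mathcal E$ for some $c>0$. Also
$$|\langle\varphi,L_1\varphi\rangle_\pi|\le C\sum_z\|\nabla_z\varphi\|\le CN\sqrt{\mathcal E}.$$
Thus, for some $c_0\in(0,1]$,
$$\langle\varphi,L\varphi\rangle_\pi\le-c_0N\mathcal E+CN .\tag{3.4}$$

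An *observable* is a function on $[0,T]\times\mathcal X$ that is continuous in time. Inside a time integral it is evaluated along the chain. Define the seminorm
$$\|V\|_*=\sup_{t,\varphi}\frac{|\mathsf E_\varphi V(t)|}{1+\mathcal E(\varphi)} .$$

LEMMA 3.2. *Let $V_1,\dots,V_M$, with $M\le N$, be observables bounded by $N^4$ such that $\mathsf E_\varphi V_j(t)\le c_0(1+\mathcal E(\varphi))$ for all $j,t,\varphi$. Then*
$$\mathbb E\Big[\max_j\sup_{t\le\tau_N}\int_0^tV_j\,ds\Big]\le C,\tag{3.5}$$
*with $C$ independent of $M$. Consequently every observable with $|V|\le N^3$ satisfies*
$$\mathbb E\sup_{t\le\tau_N}\Big|\int_0^tV\,ds\Big|\le C\big(\|V\|_*+N^{-1}\big).\tag{3.6}$$

PROOF. We use the Feynman–Kac bound for a reference measure that need not be invariant, as in [1]. Fix $j$ and $t$. For the chain started from $\omega$ at time $s$, let $g(s,\omega)$ be the expectation of $\exp(N\int_s^tV_j)$ on the event that the chain stays in $\mathcal X$ throughout $[s,t]$.

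Then $g$ vanishes off $\mathcal X$, and $-\partial_sg=(L+NV_j)g$ on $\mathcal X$. By (3.4) and the hypothesis, $-\partial_s\|g\|^2\le CN\|g\|^2$. Since $\|g(t)\|=1$, we get $\int g(0)\,d\pi\le e^{CN}$.

Let $Z$ be the random variable in (3.5). Moving a time $t\in(0,\tau_N]$ down to the nearest strictly smaller multiple of $N^{-4}$ changes each integral by at most 1. So, for the chain started from $\pi|_{\mathcal X}$,
$$\mathbb E_\pi e^{NZ}\le e^NM(TN^4+1)e^{CN}.$$
The entropy inequality gives $N\,\mathbb EZ\le CN+\log\mathbb E_\pi e^{NZ}$, which is (3.5). For (3.6), apply (3.5) to the two observables $\pm c_0V/(\|V\|_*+N^{-1})$. $\square$

3.3. *Moving particles near a step.* We need two standard tools.

First, let $\sigma$ be a $\pi$-preserving involution and suppose that $A\circ\sigma=-A$. Then $\mathsf E_\varphi[AG]=-\frac12\int A\,\nabla_\sigma(G\varphi^2)\,d\pi$, and so
$$|\mathsf E_\varphi[AG]|\le\|A\|_\infty\big(\|G\|_\infty\|\nabla_\sigma\varphi\|+\mathsf E_\varphi|\nabla_\sigma G|\big).\tag{3.7}$$

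Second, the transposition $\sigma$ of the two ends of a self-avoiding path of length $l$ is a product of transpositions along its edges $e$, each used at most twice. If these preserve the measure, telescoping gives
$$\|\nabla_\sigma\varphi\|^2\le4l\sum_{e\text{ in the path}}\|\nabla_e\varphi\|^2 .\tag{3.8}$$

Fix a step $i$, which we often omit from the notation. Introduce coordinates adapted to it,
$$z^\pm(x,j)=(x,\,Y_i(x)\pm(1+2j)),\qquad z^\pm(x)=z^\pm(x,0).$$
For $0<\delta\le\delta_0:=1/(8R)$ put $r=\lfloor\delta N\rfloor$, and define the boxes
$$B^\pm(x)=\{z^\pm(x',j):x\le x'<x+r,\ 0\le j<r\}.$$
For $Y\in\mathcal Y$, all sites $z^\pm(x,j)$ with $j\le r$ lie in the terrace adjacent to the step on the given side. Write $\nabla_{z,w}$ for the exchange of $\eta(z)$ and $\eta(w)$. The sites depend on $Y$, which is left unchanged, so this is again a $\pi$-preserving involution.

LEMMA 3.3. *We have*
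$$\text{(a)}\quad\sum_x\frac1{r^2}\sum_{w\in B^\pm(x)}\|\nabla_{z^\pm(x),w}\varphi\|^2\le\frac{C\delta}N\,\mathcal E,\qquad\quad\text{(b)}\quad\sum_x\|\nabla_{i,x}\varphi\|^2\le\frac CN\,\mathcal E .$$

PROOF. (a) Fix $Y\in\mathcal Y$, work in $L^2(\nu)$, and drop the sign. The sites $z(x,j)$ and $z(x+1,j)$ are neighbors. The sites $z(x,j)$ and $z(x,j+1)$ have a common neighbor, which is $z(x+1,j)$ or $z(x+1,j+1)$.

Join $z(x)$ to $w=z(x',j)$ by climbing to $z(x,j)$ within columns $x$ and $x+1$, then moving along level $j$, and erasing loops. This path is internal and has length at most $3r$. An edge is used for climbing by at most one $x$. It is used for horizontal motion by at most $r$ values of $x$, and for each of them by a fraction at most $1/r$ of the sites $w$. Its total weight is therefore at most 2.

Apply (3.8) and sum over $Y$. The left side of (a) is at most $24r\sum_e\|\nabla_e\varphi\|^2$, which is at most $24\delta\mathcal E/N$.

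(b) To flip $\eta(z)$ we may exchange $z$ with $w$, flip $\eta(w)$, and exchange again. Each of these maps changes $\nu$ by a bounded factor, so
$$\|\nabla_z\varphi\|^2\le C\big(\|\nabla_{z,w}\varphi\|^2+\|\nabla_w\varphi\|^2\big).$$
Take $z=z^\pm(x)$ and $\delta=\delta_0$, average over $w\in B^\pm(x)$, and sum over $x$. Each site lies in at most $r$ boxes, so (a) gives
$$\sum_x\|\nabla_{z^\pm(x)}\varphi\|^2\le C\mathcal E/N .\tag{3.9}$$

Now suppose $Y'$ is obtained from $Y$ by raising a valley at $x$. Let $\eta^1$ and $\eta^0$ be $\eta$ with the kink site filled and emptied. Then
$$\begin{aligned}\varphi(Y,\eta)-\varphi(Y',\eta)={}&[\varphi(Y,\eta)-\varphi(Y,\eta^1)]+[\varphi(Y,\eta^1)-\varphi(Y',\eta^0)]\\&+[\varphi(Y',\eta^0)-\varphi(Y',\eta)] .\end{aligned}$$
The kink site is $z^+(x)$ for $Y$ and $z^-(x)$ for $Y'$. So the first and last brackets are controlled by (3.9), and the middle one by the last term of $\mathcal E$. $\square$

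3.4. *Three replacement estimates.* The first concerns the interior of the terraces. For a smooth vector field $G$ on $\mathbb D$ put
$$Z_G=\frac1\chi\sum_{\{z,z'\}\text{ internal}}(\eta(z')-\eta(z))\,(z'-z)\cdot G\Big(\frac{z+z'}{2N}\Big).$$

LEMMA 3.4. *Let $\psi\in L^2(\mathbb D)$ depend on $t$ and $Y$ but not on $\eta$, and suppose $\|\psi\|_{L^2}\le\beta$. Then*
$$\|(u^N,\psi)^2\|_*\le C\beta^2,\qquad|\mathsf E_\varphi(u^N,\psi)|\le C\beta\sqrt{\mathcal E}.$$
*Also $|\mathsf E_\varphi Z_G|\le C(\|G\|_{L^2}+o(1))\sqrt{\mathcal E}$, where the $o(1)$ is uniform over $C^1$-bounded sets of fields $G$.*

PROOF. We have $(u^N,\psi)=\sum_za_z(\eta(z)-\rho)$ with $\sum_za_z^2\le2\beta^2/\chi^2$. Fix $Y$. Hoeffding's inequality gives $\int\exp(c(u^N,\psi)^2/\beta^2)\,d\nu\le2$ for some $c>0$. The measure $\nu$ satisfies the logarithmic Sobolev inequality
$$\operatorname{Ent}_\nu(f^2)\le C\sum_z\int(\nabla_zf)^2\,d\nu,$$
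with $C$ depending only on $\rho$ [7]. The entropy inequality and a sum over $Y$ give the first bound.

For the second bound use
$$\Big|\int(\eta(z)-\rho)f^2\,d\nu\Big|\le C\|f\|_{L^2(\nu)}\|\nabla_zf\|_{L^2(\nu)},$$
and apply Cauchy–Schwarz in $z$ and $Y$. For the third apply (3.7) to each edge, followed by Cauchy–Schwarz. $\square$

The second estimate concerns the sites along a step. Let $U_\delta^\pm(x)$ be the average of $u_w$ over $B^\pm(x)$. By Lemma 3.4,
$$\|U_\delta^\pm(x)^2\|_*\le C/\delta^2 .\tag{3.10}$$

LEMMA 3.5. *Uniformly over coefficients $\alpha_x=\alpha_x(t,Y)$ with $|\alpha_x|\le1$, and for $\varsigma=\pm1$,*
$$\text{(a)}\quad\Big\|\frac1N\sum_x\alpha_x\big(u_{z^\pm(x)}-U_\delta^\pm(x)\big)\Big\|_*\le C\sqrt\delta,\qquad\text{(b)}\quad\Big\|\frac1{N^2}\sum_x\alpha_x\,u_{z^\pm(x)}\,u_{z^-(x+\varsigma)}\Big\|_*\to0 .$$

PROOF. The observable in (a) equals
$$\frac1\chi\sum_x\frac1{r^2}\sum_{w\in B^\pm(x)}\alpha_x\big(\eta(z^\pm(x))-\eta(w)\big).$$
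By (3.7), Cauchy–Schwarz and Lemma 3.3(a), its $\mathsf E_\varphi$-mean is at most $C\sqrt{N\cdot\delta\mathcal E/N}$ in absolute value.

For (b), put $z=z^\pm(x)$ and $z'=z^-(x+\varsigma)$, which are distinct sites. The observable is $\chi^{-2}\sum_x\alpha_x(\eta(z)-\rho)(\eta(z')-\rho)$.

First replace $\eta(z)$ by its box average as in (a), using $G=\alpha_x(\eta(z')-\rho)$ in (3.7). The exchange affects $G$ for at most one of the $r^2$ sites $w$. Next replace $\eta(z')$ by its box average. Now $G$ is $\alpha_x$ times the first centered average, and an exchange changes it by at most $r^{-2}$. The total cost in $\|\cdot\|_*$ is at most $C\sqrt\delta+CN/r^2$.

What remains is $N^{-2}\sum_x\alpha_xU_\delta^\pm(x)U_\delta^-(x+\varsigma)$. By (3.10), its seminorm is at most $C/(\delta^2N)$. Let $N\to\infty$ and then $\delta\to0$. $\square$

The third estimate says that the kinks are in local equilibrium. Write $\xi_x=Y_i(x+1)-Y_i(x)$ and
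$$K_x=\frac1r\sum_{y=x}^{x+r-1}\xi_{y-1}\xi_y-\Big(\frac1r\sum_{y=x}^{x+r-1}\xi_y\Big)^2 .$$

LEMMA 3.6. $\ \big\|N^{-1}\sum_xK_x^2\big\|_*\le C(\delta+r^{-1})$.

PROOF. We have
$$K_x^2=\frac1{r^2}\sum_{y,y'\in[x,x+r)}(\xi_{y-1}-\xi_{y'})\,\xi_yK_x .$$
The terms with $y'=y$ contribute at most $C/r$. For $y'\ne y$, let $\sigma$ transpose the increments $\xi_{y-1}$ and $\xi_{y'}$, leaving $Y_i$ unchanged outside the interval between them. This map fixes $\xi_y$ and changes $K_x$ by at most $C/r$.

The transposition of $\xi_{v-1}$ with $\xi_v$ is exactly the map defining $\nabla_{i,v}$, and it preserves $\pi$. So (3.7) and (3.8) give
$$\mathsf E_\varphi K_x^2\le\frac Cr+C\Big(r\sum_{v=x}^{x+r-1}\|\nabla_{i,v}\varphi\|^2\Big)^{1/2}.$$
Average over $x$ and use Lemma 3.3(b). The result is at most $C/r+C\delta\sqrt{\mathcal E}$. $\square$

## 4. The convergence result.

We write the exact balance laws of the chain, extract a limit up to the time $\tau_N$, and show that it solves (BCF). Uniqueness then removes both the subsequence and the stopping time. In this section a test function evaluated at a lattice point $z$ means its value at $z/N$.

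4.1. *Two decompositions.* Attachment at step $i$ occurs through three channels: from the front, labeled $+$, and from behind, labeled $(-,\varsigma)$. For smooth $\psi(t,x,y)$ on $[0,T]\times\mathbb T\times\mathbb R$ and a channel $c$, put
$$J_i^c(\psi)(t)=\frac2{N^2}\sum\pm\,\psi(s,z_x).$$
The sum runs over the moves in channel $c$ at times $s\le t\wedge\tau_N$, with sign $+$ for a raising and $-$ for a lowering. Let $J_i^-=\sum_\varsigma J_i^{-,\varsigma}$.

The jumps are $O(N^{-2})$ and their total rate is $O(N^3)$. Therefore
$$J_i^c(\psi)(t)=\int_0^{t\wedge\tau_N}A^c(\psi)\,ds+M(t),\qquad\mathbb E\sup_tM(t)^2\le C_\psi/N,\tag{4.1}$$
where $M$ is a martingale. To write the drift, let
$$\vee_x=\tfrac14(1-\xi_{x-1})(1+\xi_x),\qquad\wedge_x=\tfrac14(1+\xi_{x-1})(1-\xi_x)$$
be the indicators of a valley and a peak. The kink site is $z^+(x)$ at a valley and $z^-(x)$ at a peak, and in both cases $z_x+(\varsigma,-1)=z^-(x+\varsigma)$. Substituting (2.5) into the rates gives
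$$A^+(\psi)=k_+\Big\{\Gamma(\psi)+\frac2N\sum_x\psi(z_x)\big[(1-\rho)\vee_xu_{z^+(x)}+\rho\wedge_xu_{z^-(x)}\big]\Big\},\tag{4.2}$$
$$\begin{aligned}A^{-,\varsigma}(\psi)=\frac{k_-}2\Big\{\Gamma(\psi)+\mathcal R+\frac2N\sum_x\psi(z_x)\big[&\vee_x\big((1-\rho)u_{z^-(x+\varsigma)}-\rho u_{z^+(x)}\big)\\&+\rho\wedge_x\big(u_{z^-(x)}+u_{z^-(x+\varsigma)}\big)\big]\Big\}.\end{aligned}\tag{4.3}$$
Here $\Gamma(\psi)=2\sum_x\psi(z_x)(\vee_x-\wedge_x)$. The remainder $\mathcal R$ is a sum of two observables of the type in Lemma 3.5(b), so $\|\mathcal R\|_*\to0$.

We have $2(\vee_x-\wedge_x)=\xi_x-\xi_{x-1}$ and $z_{x+1}-z_x=(1,\frac12(\xi_{x-1}+\xi_{x+1}))$. Summation by parts therefore gives
$$\Gamma(\psi)=-\frac1N\sum_x\big(\xi_x\,\partial_x\psi+\xi_{x-1}\xi_x\,\partial_y\psi\big)(x,Y_i(x))+O(N^{-1}).\tag{4.4}$$

The second decomposition is the mass balance of a terrace. For smooth $\phi$ on $[0,T]\times\mathbb T\times\mathbb R$ put
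$$Q(t)=\frac2{N^2}\sum_{z\in\mathcal T_i}\phi(t,z)(\eta(z)-\rho).$$
A raising at step $i$ removes the kink site from $\mathcal T_i$. That site was occupied if the channel is $+$, and empty otherwise. A raising at step $i+1$ adds an empty site to $\mathcal T_i$, and in channel $(-,\varsigma)$ it also removes an adatom from $z_x+(\varsigma,-1)$. Lowerings reverse these changes.

Write $\phi_\varsigma$ for the translate $\phi(t,\cdot+(\varsigma,-1)/N)$. The total effect of these moves on $Q$ is
$$\mathcal J=-(1-\rho)J_i^+(\phi)+\rho J_i^-(\phi)-\rho J_{i+1}^+(\phi)-\rho J_{i+1}^-(\phi)-\sum_\varsigma J_{i+1}^{-,\varsigma}(\phi_\varsigma).\tag{4.5}$$

Between columns $x$ and $x+1$ a step cuts one edge. This edge joins a site $a_x^+$ in front of the step to the site $a_x^-=a_x^++(\xi_x,-1)$ behind it. The pair $(a^+_x,a^-_x)$ is $(z^+(x),z^-(x+1))$ if $\xi_x=1$, and $(z^+(x+1),z^-(x))$ if $\xi_x=-1$.

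The drift of $Q$ due to internal hops is $\sum_{z\in\mathcal T_i}u_z\sum_{z'}(\phi(z')-\phi(z))$, where $z'$ runs over the neighbors of $z$ in $\mathcal T_i$. The sum over all four neighbors is $2N^{-2}\Delta\phi+O(N^{-4})$. We subtract the cut edges and add the remaining moves to obtain
$$Q(\tau_N)-Q(0)=\int_0^{\tau_N}\Big(F\int_{\Omega_i(h^N)}\phi+(u^N,\psi^N)+S_i^+-S_{i+1}^-\Big)dt+\mathcal J(\tau_N)+M'+O(N^{-1}).\tag{4.6}$$
In this formula
$$\psi^N=\big(\Delta\phi-\lambda\phi+O(N^{-1})\big)\mathbf 1_{\Omega_i(h^N)}$$
depends only on $t$ and $Y$, and is projected to $\mathbb D$. Its error term includes $N^{-1}(\chi\partial_t\phi-F\rho\phi)$. The boundary terms, computed at the indicated step, are
$$S^\pm=\frac1N\sum_x\Big(N\big(\phi(a_x^+)-\phi(a_x^-)\big)u_{a_x^\pm}-k_0\,\phi(a_x^\pm)\big(u_{a_x^+}-u_{a_x^-}\big)\Big),\tag{4.7}$$
and $N(\phi(a_x^+)-\phi(a_x^-))=\partial_y\phi-\xi_x\partial_x\phi+O(N^{-1})$.

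The term $M'$ is the value at $\tau_N$ of a martingale. Internal hops have total rate $O(N^5)$ and change $Q$ by $O(N^{-3})$. The other moves have total rate $O(N^3)$ and change $Q$ by $O(N^{-2})$. So $\mathbb E M'^2\le C_\phi/N$.

4.2. *Compactness.* Let $\tilde h^N(t)=h^N(t\wedge\tau_N)$. For $\psi\in C^\infty(\mathbb T)$ we have
$$\frac1N\sum_x\psi(x/N)\big(\tilde h_i^N(t)-\tilde h_i^N(0)\big)(x/N)=(J_i^++J_i^-)(\psi)(t).$$
By (4.1)–(4.4), Lemma 3.5, (3.10) and (3.6), this equals $\int_0^{t\wedge\tau_N}W_\delta\,ds+\epsilon_\delta(t)$, where
$$\mathbb E\int_0^{\tau_N}W_\delta^2\,ds\le C_\psi\delta^{-2},\qquad\limsup_N\mathbb E\sup_t|\epsilon_\delta(t)|\le C_\psi\sqrt\delta .$$
This holds for every small $\delta$, so these real processes are asymptotically equicontinuous in probability. The functions $\tilde h_i^N(t)$ are uniformly bounded and 1-Lipschitz. Hence $\tilde h^N$ is tight in the Skorokhod space $D([0,T];C(\mathbb T)^n)$, and its limit points are continuous.

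Let $(e_q)_{q\ge1}$ be the real trigonometric basis of $L^2(\mathbb D)$, and let $\Pi_M$ be the projection on its first $M$ elements. Put
$$\hat u_q^N(t)=\mathbf 1_{\{t<\tau_N\}}(u^N(t),e_q).$$
By Lemma 3.4 and (3.6), $\mathbb E\|\hat u_q^N\|_{L^2(0,T)}^2\le C$.

Apply Skorokhod's representation theorem [10] to $\tau_N$, $\tilde h^N$, the primitives of the $\hat u_q^N$ and their $L^2$ norms. Along a subsequence of any given subsequence we may then realize the chains on one probability space so that, almost surely,
$$\tau_N\to\tau,\qquad\tilde h^N\to h\ \text{ uniformly},\qquad\hat u_q^N\rightharpoonup\hat u_q\ \text{ weakly in }L^2(0,T)\text{ for each }q .\tag{4.8}$$
The path $h$ stays in $\mathcal K$ and starts from $h^0$. If $\tau<T$, then $h(\tau)$ satisfies one of the inequalities (3.3) with equality. In particular $\tau>0$. In Sections 4.3 and 4.4, all limits in $N$ are taken along this subsequence.

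4.3. *Limits of bulk and boundary sums.*

LEMMA 4.1. *Almost surely the $\hat u_q$ are the coefficients of a function $u\in L^2((0,\tau)\times\mathbb D)$, and*
$$\int_0^\tau\sum_i\|u(t)\|^2_{H^1(\Omega_i(t))}\,dt<\infty .$$
*Moreover, let $\Psi:[0,T]\times\mathcal K\to L^2(\mathbb D)$ be continuous, and let $\psi^N(t,Y)-\Psi(t,h^N)\to0$ in $L^2(\mathbb D)$, uniformly on $[0,T]\times\mathcal Y$. Then, in probability,*
$$\int_0^{\tau_N}(u^N,\psi^N)\,dt\to\int_0^\tau(u,\Psi(t,h))\,dt .\tag{4.9}$$

PROOF. STEP 1. Let $g_1,g_2,\dots$ list the finite sums $\sum_qg_{j,q}(t)e_q$ whose coefficients are rational polynomials. By Lemma 3.4 there is a constant $C_1$, independent of $j$, such that the observables
$$V_j=(u^N,g_j(t))-C_1\|g_j(t)\|_{L^2}^2$$
satisfy the hypothesis of Lemma 3.2. Apply (3.5) to $V_1,\dots,V_M$. Let $N\to\infty$ using Fatou's lemma, and then let $M\to\infty$. We find that, almost surely,
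$$\sup_j\sum_q\int_0^T\big(\hat u_q\,g_{j,q}-C_1g_{j,q}^2\big)\,dt<\infty .$$
Hence $\sum_q\|\hat u_q\|_{L^2(0,T)}^2<\infty$.

STEP 2. The range of $\Psi$ is compact, so $\Pi_M\Psi\to\Psi$ uniformly. By Lemma 3.4 and (3.6), replacing $\psi^N$ by $\Pi_M\Psi(t,h^N)$ in (4.9) causes an error whose mean tends to zero as $N\to\infty$ and then $M\to\infty$. For $\Pi_M\Psi$ the convergence follows from (4.8). Letting $M\to\infty$ proves (4.9).

STEP 3. Let $O$ be the random open set of points $(t,x,y)\in(0,\tau)\times\mathbb D$ that lie on no step of $h(t)$. Choose smooth vector fields $G_1,G_2,\dots$ on $(0,T)\times\mathbb D$, with two spatial components and compact supports, such that for every open set $O'$ those supported in $O'$ are $C^1$-dense in $C_c^\infty(O';\mathbb R^2)$.

On the event $\{\operatorname{supp}G_j\subset O\}$, no cut edge comes near the support of $G_j$ once $N$ is large. Summation by parts then gives $Z_{G_j}=-(u^N,\operatorname{div}G_j)+O(N^{-1})$. Repeat Step 1 with $V_j=Z_{G_j}-C_1\|G_j(t)\|_{L^2}^2$, using (4.9). Almost surely,
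$$\sup_{j:\ \operatorname{supp}G_j\subset O}\ \int_O\big(-u\operatorname{div}G_j-C_1|G_j|^2\big)<\infty .$$
By the Riesz representation theorem, the spatial gradient of $u$ in $O$ is square integrable. $\square$

For a function $g$ on $\{-1,1\}^2$, let $\bar g(p)$ be its mean when its two arguments are independent with mean $p$.

LEMMA 4.2. *Let $\psi$ be continuous on $[0,T]\times\mathbb T\times\mathbb R$, and suppose that $\alpha_x(t,Y)-\psi(t,x/N,Y_i(x)/N)\to0$ uniformly. Let $w_x$ be either $1$ or $u_{z^\pm(x+b)}$, for a fixed $b\in\{-1,0,1\}$. Correspondingly, let $w$ be $1$ or $u_i^\pm$. Then, in probability,*
$$\int_0^{\tau_N}\frac1N\sum_x\alpha_x\,g(\xi_{x-1},\xi_x)\,w_x\,dt\to\int_0^\tau\!\!\int_{\mathbb T}\psi(t,x,h_i)\,\bar g(\partial_xh_i)\,w\,dx\,dt .$$

PROOF. STEP 1. Let $\beta$ be a random continuous function, and let $\beta_x^N(t)$ be random coefficients with $\beta_x^N(t)-\beta(t,x/N)\to0$ almost surely, uniformly in $x$ and $t<\tau_N$. We claim that
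$$\mathbf 1_{\{t<\tau_N\}}\frac1N\sum_x\beta_x^N\,g(\xi_{x-1},\xi_x)\to\mathbf 1_{\{t<\tau\}}\int_{\mathbb T}\beta\,\bar g(\partial_xh_i)\,dx\tag{4.10}$$
in $L^2(0,T)$, in probability.

It suffices to treat $g=1$, $\xi_{x-1}$, $\xi_x$ and $\xi_{x-1}\xi_x$. In the first three cases the claim follows from (4.8), because the bounded functions $\partial_x\tilde h_i^N(t)$ converge weakly to $\partial_xh_i(t)$.

In the last case, replace $\xi_{x-1}\xi_x$ by its average over a block of length $r$. The error is controlled by the modulus of continuity of $\beta$ at scale $\delta$. By Lemma 3.6 and (3.6), we may then replace this average by the square of the block average of $\xi$. The second error has mean square at most $C\delta+o(1)$, apart from the factor $\|\beta\|_\infty^2$.

The block average of $\xi$ converges uniformly to $\delta^{-1}(h_i(t,\cdot+\delta)-h_i(t,\cdot))$. As $\delta\to0$, this tends to $\partial_xh_i$ boundedly almost everywhere. This proves (4.10), and with it the lemma for $w=1$.

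STEP 2. Now let $w_x=u_{z^\pm(x+b)}$. By Lemma 3.5(a) and (3.6), we may replace $w_x$ by $U_\delta^\pm(x+b)$, with an error of mean at most $C\sqrt\delta+o(1)$.

For $a\in\mathbb T$ and $h\in\mathcal K$, let $\Psi_\delta(a,h)\in L^2(\mathbb D)$ be $(2\delta^2)^{-1}$ times the indicator of
$$\{(x,y):a<x<a+\delta,\ \ 0<\pm(y-h_i(x))<2\delta\}.$$
This depends continuously on $(a,h)$. The average $U_\delta^\pm(x+b)$ is the pairing of $u^N$ with the normalized indicator of the cells of its box. That function differs from $\Psi_\delta(x/N,h^N)$ by $o(1)$ in $L^2$, uniformly.

As in Step 2 of Lemma 4.1, we may therefore replace $U_\delta^\pm(x+b)$ by $(u^N,\Pi_M\Psi_\delta(x/N,h^N))$. The mean error vanishes as $N\to\infty$ and then $M\to\infty$. We are left with
$$\sum_{q\le M}\int_0^T\hat u_q^N(t)\;\frac1N\sum_x\alpha_x\,\big(\Psi_\delta(x/N,h^N),e_q\big)\,g(\xi_{x-1},\xi_x)\,dt .$$
In each term the first factor converges weakly by (4.8), and the second converges strongly by (4.10). Letting $N\to\infty$ and then $M\to\infty$ gives the asserted limit, with $(u,\Psi_\delta(x,h))$ in place of $u_i^\pm(x)$.

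Finally, by Lemma 4.1, the function $u(t,x,h_i(t,x)\pm y)$ is in $L^2(0,\tau;H^1(\mathbb T\times(0,1/R)))$. So $(u,\Psi_\delta(x,h))\to u_i^\pm$ in $L^2((0,\tau)\times\mathbb T)$ as $\delta\to0$. $\square$

4.4. *Identification of the limit.*

PROPOSITION 4.3. *Almost surely, $(h,u)$ solves* (BCF) *on $[0,\tau]$ with initial train $h^0$.*

PROOF. STEP 1. Write $p=\partial_xh_i$. For both $g=\vee$ and $g=\wedge$ we have $2\bar g(p)=m(p)$. Also
$$(1-\rho)u^++\rho u^-=u^+-\rho[u],\qquad(1+\rho)u^--\rho u^+=u^--\rho[u].$$
Apply Lemma 4.2 to (4.1)–(4.4). In probability,
$$J_i^\pm(\psi)(\tau_N)\to k_\pm\int_0^\tau\!\!\int_{\mathbb T}\Big(-p\,\frac d{dx}\big[\psi(t,x,h_i)\big]+m(p)\big(u_i^\pm-\rho[u]_i\big)\psi(t,x,h_i)\Big)dx\,dt .\tag{4.11}$$
Each channel $(-,\varsigma)$ contributes half of the limit of $J_i^-$. The limit is unchanged if $\psi$ is replaced by $\psi_\varsigma$, since Lemma 4.2 allows the coefficients to depend on $N$.

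STEP 2. If $\psi=\psi(t,x)$, we have the exact identity
$$\Big[\frac1N\sum_x(\psi\,h_i^N)(t,x/N)\Big]_{t=0}^{t=\tau_N}-\int_0^{\tau_N}\frac1N\sum_x(\partial_t\psi\;h_i^N)(t,x/N)\,dt=(J_i^++J_i^-)(\psi)(\tau_N).$$
Pass to the limit for a countable dense set of $\psi$. This shows that $h_i$ is a weak solution of
$$\partial_th_i-k\,\partial_x^2h_i=m(p)\sum_\pm k_\pm\big(u_i^\pm-\rho[u]_i\big),\qquad h_i(0)=h_i^0 .$$
The right side is in $L^2((0,\tau)\times\mathbb T)$ by Lemma 4.1 and the trace theorem, and $h_i^0\in H^1(\mathbb T)$. Expanding in Fourier series, we get $h_i\in H^1(0,\tau;L^2)\cap L^2(0,\tau;H^2)$.

Thus (2.2) holds. After an integration by parts, the limit in (4.11) becomes $\int_0^\tau\int j_i^\pm\,\psi(t,x,h_i)\,dx\,dt$.

STEP 3. Let $\phi$ have its time support in $(0,t_0)$, and work on the event $\{\tau>t_0\}$. The left side of (4.6) then vanishes for large $N$.

The bulk term converges by (4.9). For the boundary terms, split the sum (4.7) according to the value of $\xi_x$ and apply Lemma 4.2. The time integral of $S^\pm$ converges to that of
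$$\int_{\mathbb T}\big(u^\pm\,\partial_\perp\phi-k_0[u]\,\phi\big)\,dx,$$
evaluated on the relevant step. The term $\mathcal J$ converges by Steps 1 and 2.

Green's formula on the Lipschitz domain $\Omega_i$ reads
$$\int_{\Omega_i}u\,\Delta\phi+\int_{\mathbb T}u_i^+\,\partial_\perp\phi\,dx-\int_{\mathbb T}u_{i+1}^-\,\partial_\perp\phi\,dx=-\int_{\Omega_i}\nabla u\cdot\nabla\phi .$$
So the time integral of the following expression vanishes:
$$\begin{aligned}\int_{\Omega_i}\big(\nabla u\cdot\nabla\phi+(\lambda u-F)\phi\big)&+\int_{\mathbb T}\big(k_0[u]_i+(1-\rho)j_i^+-\rho j_i^-\big)\,\phi(t,x,h_i)\,dx\\&+\int_{\mathbb T}\big(-k_0[u]_{i+1}+\rho j_{i+1}^++(1+\rho)j_{i+1}^-\big)\,\phi(t,x,h_{i+1})\,dx .\end{aligned}$$

Let $t_0$ be rational, and let $\phi$ run through countably many products of a function of $t$ and a function of $(x,y)$, each taken from a dense set. Almost surely, for almost every $t<\tau$, the expression vanishes for all smooth $\phi(x,y)$. By density it vanishes for all $\phi\in H^1(\Omega_i(t))$. Summing over $i$, with a separate $\phi$ on each terrace, gives (2.4). $\square$

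4.5. *The full result.*

PROOF OF THEOREM 2.3. (a) Let $T^*$ be the supremum of the times $T$ for which a solution exists on $[0,T]$. Proposition 4.3 gives $T^*>0$. By Proposition 3.1, these solutions are restrictions of a single pair, which we call $(\bar h,\bar u)$ during this proof.

Suppose that $T^*<\infty$ and that the gap of $\bar h$ is bounded below on $[0,T^*)$. By Proposition 3.1, we can choose $R$ so that $\bar h(t)$ satisfies (3.3) with $R/2$ in place of $R$ for all $t<T^*$. Carry out the construction above with $T=T^*+1$.

This produces a solution $h$ on $[0,\tau]$. Necessarily $\tau\le T^*<T$, so $h(\tau)$ satisfies one of the inequalities (3.3) with equality. But $h$ is continuous and equals $\bar h$ on $[0,\tau)$, which contradicts the choice of $R$. When $n=1$ the gap is always $\ell$, so $T^*=\infty$.

(b) Given $T<T^*$, choose $R$ so that $\bar h$ satisfies (3.3) strictly on $[0,T]$. By Propositions 4.3 and 3.1, every limit in (4.8) agrees with $(\bar h,\bar u)$ on $[0,\tau]$. Equality in (3.3) is then impossible at time $\tau$, so $\tau=T$.

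Since $\tilde h^N\to\bar h$ uniformly, the chain does not leave $\mathcal X$ during $[0,T]$ once $N$ is large. Thus $\tilde h^N=h^N$ and $\tau_N=T$. The two assertions now follow along the subsequence from (4.8) and (4.9). The limits are deterministic and the original subsequence was arbitrary, so both hold in probability along the full sequence. $\square$

## 5. Closing remarks.

5.1. *The effect of the coverage.* The terms containing $\rho$ have a simple origin. An attachment does not only consume an adatom. It also transfers a site from the lower terrace to the upper one. This transfer produces the advective term in (2.3) and the jump term in (2.1), which correspond to the corrections discussed in [5, 8].

They are visible even for a straight step. Take $n=1$, $k_-=k_0=0$ and $h^0$ constant, and put $a=\ell\sqrt\lambda/2$. Solving (2.1)–(2.3) shows that the step moves with the constant speed
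$$\frac F\lambda\left(\frac2{k_+}+\frac{\coth a+(1-2\rho)^2\tanh a}{2\sqrt\lambda}\right)^{-1}.$$
The usual BCF conditions, with the same coefficients, give this formula with $\rho=0$. By Theorem 2.3 they therefore give the wrong speed for the lattice model whenever $F\ne0$, at every $\rho\in(0,1)$.

5.2. *What is not covered.* Three restrictions in the theorem are substantive.

1. We assume $\lambda>0$, that is, a finite diffusion length, as in [3]. Desorption is used in (3.4), in Lemmas 3.3(b) and 3.4, and for coercivity in Proposition 3.1. Without it, the mean density on a terrace would have to be controlled through the kinks alone.

2. Our steps are lattice paths without overhangs, and the model has no island nucleation, edge diffusion or elastic interaction. Closed islands and growth spirals are not included.

3. For $n\ge2$ we say nothing about the motion after two steps touch. The suppression of crossings should then contribute a reflection term to (2.2).
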